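\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\size}[1]{\left\Vert#1\right\Vert}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\QQ}{\mathbb{Q}}

\title{Nearly Optimal Edge Bounds for List Critical\\ and Alon--Tarsi Critical Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is $k$-list-critical if it is not $(k-1)$-choosable but all its proper
subgraphs are. Online $k$-list-critical and $k$-Alon--Tarsi-critical graphs are
defined in the same way. For large $k$, the best known lower bounds on the
average degree of such a graph, other than $K_k$, are $k-1+\frac1{24}$ for list
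coloring and $k-1+O(\frac1k)$ for the Alon--Tarsi number. We prove that in all
three settings $2\size{G}\ge(k-\frac Ck)|G|-k$, where $C$ is an absolute
constant. This is optimal apart from the value of $C$. It implies that, for
large $k$, the least average degree of such a graph other than $K_k$ is exactly
$k-1+\frac{k-3}{2k-1}$. A shorter argument gives $k-1+\frac18$ for every
$k\ge11$.
\end{abstract}

\section{Introduction}
We write $|G|$ and $\size{G}$ for the numbers of vertices and edges of $G$, and
$d(G)$ for its average degree. A graph is \emph{$k$-critical} if it has no
$(k-1)$-coloring but each of its proper subgraphs has one. Let $k\ge4$.
Dirac~\cite{Dirac} showed that a $k$-critical graph $G\ne K_k$ satisfies
\begin{equation}\label{dirac}
2\size{G}\ge(k-1)|G|+k-3.
\end{equation}
Gallai~\cite{Gallai} showed that it has $d(G)\ge k-1+\frac{k-3}{k^2-3}$. Fifty
years later, Kostochka and Yancey~\cite{KY} found the right density: every
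$k$-critical graph satisfies
\begin{equation}\label{ky}
2\size{G}\ge\Big(k-\frac2{k-1}\Big)|G|-\frac{k(k-3)}{k-1}.
\end{equation}

We study the same problem for stronger kinds of coloring. Let $h$ be an
integer-valued function on $V(G)$. The graph $G$ is \emph{$h$-choosable} if it
can be properly colored from any lists of sizes $h(v)$. It is \emph{online
$h$-choosable} if this can be done when the colors are revealed one at a time;
see~\cite{Schauz09}. The \emph{graph polynomial} is
$P_G=\prod_{uv\in E(G)}(z_u-z_v)$, defined up to sign. A monomial is
\emph{admissible} if each $z_v$ has exponent less than $h(v)$, and $G$ is
\emph{$h$-AT} if some admissible monomial has a nonzero coefficient in $P_G$.
This is equivalent to the usual definition by orientations. An $h$-AT graph is
$h$-choosable, by Alon and Tarsi~\cite{AT}, and even online $h$-choosable, by
Schauz~\cite{Schauz10}. A graph is \emph{$k$-AT-critical} if it is not
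$(k-1)$-AT but all its proper subgraphs are. We define \emph{$k$-list-critical}
and \emph{online $k$-list-critical} likewise, and we let $\CC_k$ be the class of
graphs that are critical in at least one of these three senses.

Gallai's bound holds for list coloring. It was improved by Kostochka and
Stiebitz~\cite{KS}, and then by Kierstead and Rabern~\cite{KR}, who also treated
the other two settings. Cranston and Rabern~\cite{CR} proved that for $k\ge7$
every $k$-AT-critical $G\ne K_k$ has
\[
d(G)\ge k-1+\frac{(k-3)(2k-5)}{k^3+k^2-15k+15}.
\]
To our knowledge this is still the record for AT-critical graphs. For list
coloring there are later improvements by Rabern~\cite{Rab16,Rab18}, which also
hold online, and by Bradshaw, Choi, Kostochka, and Xu~\cite{BCKX,BCKX2}. In all
these bounds the gain over $k-1$ is $O(1/k)$. The first constant gain is due to
Bradshaw~\cite{Brad}, who obtained $\frac1{28}$ for all $k$ and $\frac1{24}$ for
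$k\ge352$, for both list and correspondence coloring. He suggested that for
graphs with many vertices the true gain tends to $1$ as $k\to\infty$, as it does
in~\eqref{ky}. Our main result proves this for all of $\CC_k$, with an error term
of the correct order.

\begin{thm}\label{main}
There is an absolute constant $C$ such that, for all $k\ge4$, every $G\in\CC_k$
satisfies
\[
2\size{G}\ge\Big(k-\frac Ck\Big)|G|-k.
\]
If $G$ is also $(k-1)$-colorable, then $d(G)>k-\frac Ck$.
\end{thm}

For large $k$, this yields the best possible version of the Cranston--Rabern
theorem.

\begin{cor}\label{exact}
There is a $k_0$ such that, for all $k\ge k_0$, every $G\in\CC_k$ other than
$K_k$ has
\[
d(G)\ge k-1+\frac{k-3}{2k-1}.
\]
\end{cor}

Our $C$ and $k_0$ are very large, so we also give an explicit bound.

\begin{thm}\label{eighth}
If $k\ge11$, then every $G\in\CC_k$ other than $K_k$ has $d(G)\ge k-1+\frac18$.
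\end{thm}

Theorem~\ref{eighth} improves the record for AT-critical graphs when $k\ge11$,
and for list-critical graphs when $k\ge12$; see Table~\ref{tab}.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$k$ & AT \cite{CR} & List \cite{BCKX,Brad} & Here & Haj\'os graph\\
\hline
11 & 0.1045 & 0.1250 & \textbf{0.1250} & 0.3810\\
12 & 0.1002 & 0.1111 & \textbf{0.1250} & 0.3913\\
20 & 0.0733 & 0.0833 & \textbf{0.1250} & 0.4359\\
100 & 0.0188 & 0.0357 & \textbf{0.1250} & 0.4874\\
1000 & 0.0020 & 0.0417 & \textbf{0.1250} & 0.4987\\
large & $\sim2/k$ & $1/24$ & $\frac{k-3}{2k-1}$ & $\frac{k-3}{2k-1}$\\
\hline
\end{tabular}
\caption{Lower bounds on $d(G)-(k-1)$ for critical graphs $G\ne K_k$. The last
column is the value attained by the graph $G_2$.}
\label{tab}
\end{table}

Graphs from the Haj\'os construction show that Theorem~\ref{main} and
Corollary~\ref{exact} are sharp. Link $j$ copies of $K_{k-1}$ in a path by $j-1$
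disjoint edges. Form $G_j$ by adding a vertex $y$ adjacent to every vertex that
is not on a linking edge. In a $(k-1)$-coloring, each clique would use the color
of $y$ on an end of a linking edge, and there are too few such edges. Every
vertex except $y$ has degree $k-1$, and $G_j-y$ is connected, so all proper
subgraphs of $G_j$ are $(k-2)$-degenerate. Hence $G_j$ is critical in all three
senses. We have $d(G_2)=k-1+\frac{k-3}{2k-1}$ and $d(G_j)\to k-\frac2{k-1}$. We
do not determine whether~\eqref{ky} itself holds throughout $\CC_k$, and we prove
nothing new for $k\le10$ or for correspondence coloring.

The proof of Theorem~\ref{main} uses the potential method of~\cite{KY}, together
with an operation from that paper: replacing a vertex by a twin of a neighbor. As
in~\cite{BCKX,Brad}, the induction runs over multigraphs with variable list
sizes. Kostochka and Yancey justify the replacement by identifying color classes,
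which we cannot do, and for us the replacement may fail. The new point is that
each failure is witnessed by a set of small cost, and that different vertices of
a clique have \emph{disjoint} witnesses. This lets us trace the failures to small
edge cuts and count them.

Section~\ref{warmup} proves Theorem~\ref{eighth}. Section~\ref{potential} sets up
the induction, and Section~\ref{discharging} completes it by discharging. The
reducibility lemmas are proved in Section~\ref{reducible}, which relies only on
the definitions at the start of Section~\ref{warmup}.

\section{A constant gain, by counting}\label{warmup}
From now on $r=k-1$. A \emph{pair} $(G,h)$ consists of a loopless multigraph $G$
and a function $h\colon V(G)\to\mathbb{Z}$ with $h\le r$. We usually omit $h$,
and subgraphs inherit it. The polynomial $P_G$ has one factor for each edge. We
write $e(A,B)$ for the number of edges between disjoint sets $A$ and $B$, and
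$\partial Z$ for $e(Z,V(G)\setminus Z)$. Two sets are \emph{nonadjacent} if they
are disjoint and no edge joins them.

The \emph{excess} of a vertex is $x(v)=d(v)-h(v)$, and its \emph{deficiency} is
$f(v)=r-h(v)$. A vertex is \emph{low} if $d(v)=h(v)=r$. A \emph{low clique} is a
nonempty set of low vertices, any two joined by exactly one edge. Two vertices
are \emph{twins} if both have $h=r$, they are joined by exactly one edge, and
they have the same number of edges to each other vertex. This relation splits the
vertices into \emph{twin classes}.

For $Z\subseteq V(G)$, the \emph{residual pair} on $Z$ is $(G[Z],h_Z)$, where
$h_Z(v)=h(v)-e(v,V(G)\setminus Z)$. Passing to it preserves excess. Following
Kierstead and Rabern~\cite{KR}, we call a nonempty pair \emph{irreducible} if no
residual pair on a nonempty set is AT. In that case $x(v)\ge0$ for all $v$, and
every nonempty residual pair is again irreducible. A pair is \emph{minimal} if it
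is not AT but all its proper induced subgraphs are.

\begin{lem}\label{basic}
Every minimal pair is irreducible, and so is $(G,k-1)$ for every $G\in\CC_k$. If
$G\in\CC_k$ is not $(k-1)$-colorable, then it is $k$-critical; if also
$G\ne K_k$, then $d(G)\ge k-1+\frac{k-3}{2k-1}$.
\end{lem}
\begin{proof}
The terms of $P_G$ of highest total degree in the variables of $Z$ sum to
\[
\pm P_{G-Z}\,P_{G[Z]}\prod_{v\in Z}z_v^{e(v,V(G)\setminus Z)}.
\]
So if $G-Z$ is $h$-AT and $G[Z]$ is $h_Z$-AT, then $G$ is $h$-AT. The same
implication holds with ``choosable'' or ``online choosable'' in place of ``AT''
(see~\cite{Schauz09} and \cite[Section~2]{KR}). Since AT implies both of these
properties, the first sentence follows.

Proper subgraphs of a graph in $\CC_k$ are $(k-1)$-colorable, which gives
$k$-criticality. The last bound follows from~\eqref{dirac} when $|G|\le2k-1$, and
from~\eqref{ky} when $|G|\ge2k-1$.
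\end{proof}

A \emph{Gallai forest} is a simple graph in which every block is a clique or an
odd cycle. Choose a root in each component. For a block $B$ with at least two
vertices, let $B^\circ$ be $V(B)$ minus the vertex closest to the root. The roots
and the sets $B^\circ$ partition the forest.

\begin{proof}[Proof of Theorem~\ref{eighth}]
By Lemma~\ref{basic} we may assume that $G$ is $r$-colorable and irreducible,
with $h\equiv r\ge10$. Let $L$ be the set of low vertices and $H$ the set of all
others. It suffices to show that $|L|\le\sum_{y\in H}(8x(y)-1)$.

By Lemma~\ref{local}(5), $G[L]$ is a Gallai forest. Root it, and say it has $a$
components. For a block $B$, put $m_B=|B^\circ|$. Put $s_B=|B|$ if $B$ is a
clique, and $s_B=3$ otherwise. Since $2\size{B}\le s_Bm_B$, counting the edges
between $L$ and $H$ gives
\begin{equation}\label{edges}
ar+\sum_Bm_B(r-s_B)\le\sum_{y\in H}(r+x(y)).
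\end{equation}
Call $B$ \emph{large} if $m_B\ge\frac{r+1}2$ and $B$ is a clique, and
\emph{small} otherwise. Let $b$ be the number of small blocks. Low vertices have
degree $r$, so large blocks are disjoint, and hence their sets $B^\circ$ are
pairwise nonadjacent. We claim that
\begin{equation}\label{large}
\sum_{B\text{ large}}(m_B-3)\le b+\sum_{y\in H}(4x(y)-2).
\end{equation}

First consider the large blocks $B$ such that $B^\circ$ contains two vertices
that are not twins. Take these two as anchors in Lemma~\ref{anchor}. Each other
$v\in B^\circ$ fails to be a twin of some anchor, so it has a neighbor
$y_v\notin B$ that is not adjacent to that anchor. If $y_v$ is low, then it lies
in $D^\circ$ for a small block $D$ that hangs from $v$, and different vertices
$v$ give different blocks $D$. Applying Lemma~\ref{anchor} with $Y$ the set of
all $y_v$, we see that these blocks $B$ contribute at most
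$b+\sum_H(x(y)+1)$ to the left side of~\eqref{large}.

In every other large block, $B^\circ$ consists of $m=m_B$ twins. As $G$ contains
no $K_{r+1}$, these twins have two nonadjacent common neighbors $y$ and $y'$.
Lemma~\ref{local}(4) gives $x(y)+x(y')\ge m-1$. Let each $y\in H$ spread a charge
of $x(y)-1$ evenly over its $r+x(y)$ edges. Then $B^\circ$ receives at least
$\frac{m(m-3)}{r+m-1}\ge\frac{m-3}3$. So these blocks contribute at most
$3\sum_H(x(y)-1)$, and~\eqref{large} follows.

Now add $\frac4{r+1}$ times~\eqref{edges} to $\frac32$ times~\eqref{large}, and
move $\frac32b$ to the left. The right side is at most $\sum_H(8x(y)-1)$. On the
left each root contributes at least $1$, so it remains to check that each block
contributes at least $m=m_B$.

A large block contributes $\frac32(m-3)+\frac{4m(r-m-1)}{r+1}$, where
$6\le m\le r-1$. If $m\ge9$, the first term suffices. If $m\le8$, the first term
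is at least $m-\frac32$ and the second is at least $2$. A small block contributes
$\frac{4m(r-s_B)}{r+1}-\frac32$, where $s_B\le\frac{r+2}2$. If $m\ge4$, this is
at least $\frac{16}{11}m-\frac32\ge m$. If $m\le3$, then $s_B=m+1$, and it is at
least $\frac{4m(9-m)}{11}-\frac32\ge m$.
\end{proof}

\section{A refined statement, with potentials}\label{potential}
Put $M=300$ and $\theta=5M$. For a constant $C\ge2$, define the \emph{potential}
of a pair by
\[
\rho(G)=2\size{G}+\sum_{v\in V(G)}\Big(2f(v)-r-1+\frac Cr\Big).
\]
The following statement is the one we prove by induction.

\begin{thm}\label{tech}
There are constants $C$ and $r_0$ such that, for all $r\ge r_0$, every
$r$-colorable irreducible pair has $\rho(G)\ge\theta$.
\end{thm}

The \emph{cost} $c(Z)$ of a set $Z\subseteq V(G)$ is the potential of the
residual pair on $Z$. Direct calculation gives the following, where $Y$ and $Z$
are disjoint:
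\begin{align}
c(Z)&=\partial Z+\sum_{v\in Z}\Big(x(v)+f(v)-1+\frac Cr\Big),\label{c1}\\
c(Y\cup Z)&=c(Y)+c(Z)-2e(Y,Z),\label{c2}\\
\rho(G)&=\rho(G-Z)+c(Z).\label{c3}
\end{align}

In this section and the next, $r$ is sufficiently large and $G$ is an
$r$-colorable irreducible pair with $\rho(G)<\theta$. We choose $G$ with the
fewest vertices, then with the least potential, and then with the most pairs of
twins. Write $V=V(G)$, and fix an $r$-coloring of $G$. A low vertex $u$ has $r$
edges and sees at most $r-1$ colors, so two of its edges lead to vertices of the
same color (possibly to the same vertex). Fix two such edges, and call them the
\emph{repeated edges} of $u$.

\begin{lem}\label{gap}
Every nonempty $Z\subsetneq V$ has $c(Z)\ge\theta$, and $G$ is minimal.
\end{lem}
\begin{proof}
The residual pair on $Z$ is irreducible, $r$-colorable, and smaller than $G$, so
$c(Z)\ge\theta$. If $G$ is not minimal, then $G-Z$ is minimal for some nonempty
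$Z\subsetneq V$. Then $\rho(G-Z)\ge\theta$, and~\eqref{c3} gives
$\rho(G)\ge2\theta$, a contradiction.
\end{proof}

\begin{lem}\label{ore}
There is no low clique $T$ of size $r-1$ whose vertices are all adjacent to two
distinct vertices $y,y'\notin T$.
\end{lem}
\begin{proof}
Otherwise $y$ and $y'$ have the same color, so they are nonadjacent. Delete $T$,
and identify $y$ and $y'$ to a vertex $y^*$ with $f(y^*)=f(y)+f(y')$. The
resulting pair $G^*$ is $r$-colorable, and by Lemma~\ref{contract} it is not AT.
Let $G^*[W^*]$ be minimal. Then $y^*\in W^*$, because $G$ is minimal, and
$\rho(G^*[W^*])\ge\theta$ by the choice of $G$. Let
$W=(W^*-y^*)\cup T\cup\{y,y'\}$. Compared with $G^*[W^*]$, the pair $G[W]$ has
$r$ more vertices, $\binom{r-1}2+2(r-1)$ more edges, and the same total
deficiency. So $\rho(G[W])=\rho(G^*[W^*])+C-2\ge\theta$. Now~\eqref{c3} and
Lemma~\ref{gap} give $\rho(G)\ge\theta$, a contradiction.
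\end{proof}

Let $K$ be a low clique and let $u\in K$. We call a vertex $w\notin K$
\emph{replaceable} for $(K,u)$ if all of the following hold:
\begin{enumerate}
\item $w$ is joined to each vertex of $K$ by exactly one edge, and $x(w)<|K|$;
\item $w$ is not an end of a repeated edge of $u$;
\item if $w$ is low, then its twin class differs from that of $u$ and is no
larger.
\end{enumerate}

\begin{lem}\label{witness}
For each $w$ that is replaceable for $(K,u)$ there is a set
$Z_w\subseteq V\setminus N[K]$ with the following properties.
\begin{enumerate}
\item $\theta\le c(Z_w)<2e(w,Z_w)$.
\item If $Q$ is a clique containing $K$ and $w$, then $c(Z_w)<2(r+1-|Q|)$.
\item If $w$ and $w'$ are adjacent and both replaceable for $(K,u)$, then
$Z_w\cap Z_{w'}=\emptyset$.
\end{enumerate}
\end{lem}
\begin{proof}
Form $G_w$ by deleting $w$ and adding a twin of $u$, which we again call $w$. The
repeated edges of $u$ avoid $w$, so $N[u]-w$ uses at most $r-1$ colors. Hence
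$G_w$ is $r$-colorable. By Lemma~\ref{twin}(1) it is not AT. Choose $W$ such that
$G_w[W]$ is minimal, and put $Z_w=V\setminus W$.

Since $G$ is minimal, $w\in W$. The vertices of $K+w$ are low in $G_w$, and a
minimal pair has no vertex of negative excess. So $W$ contains all neighbors of
$w$ in $G_w$, and in turn all of $N[K]$. Comparing the edges and the deficiency
at $w$, and using~\eqref{c3}, we get
\begin{equation}\label{change}
\rho(G_w[W])=\rho(G)-c(Z_w)+2e(w,Z_w)-2x(w).
\end{equation}

Suppose that $Z_w=\emptyset$. Then $G_w$ is a counterexample with potential
$\rho(G)-2x(w)$, so $x(w)=0$. Thus either $w$ is low in $G$, or $h(w)<r$ and $w$
has no twin in $G$. Pairs of twins that avoid $w$ remain twins in $G_w$. So in
both cases $G_w$ has more pairs of twins than $G$, contrary to our choice.

Hence $Z_w\ne\emptyset$. Now $c(Z_w)\ge\theta$ by Lemma~\ref{gap}, and
$\rho(G_w[W])\ge\theta>\rho(G)$. So~\eqref{change} gives
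$c(Z_w)<2e(w,Z_w)-2x(w)$, which proves (1). It also proves (2), since $Z_w$
misses $Q$ and so $e(w,Z_w)\le r+x(w)-(|Q|-1)$. Finally, Lemma~\ref{twin}(2)
shows that $G-(Z_w\cap Z_{w'})$ is not AT. As $G$ is minimal, (3) follows.
\end{proof}

\section{Discharging}\label{discharging}

\subsection{Overview and the Rule}
We discharge inside a carefully chosen subset of $V$. Since
$c(V)=\rho(G)<\theta$, the set $Z=V$ satisfies
\begin{equation}\label{viol}
c(Z)\le\frac r{20}\qquad\text{and}\qquad c(Z)<\theta+\frac12\,\partial Z.
\end{equation}
Fix a nonempty set $Z$ that satisfies~\eqref{viol} and is minimal under
inclusion, and put $n=|Z|$. The point of this choice is that each proper subset
of $Z$ with small cost has a small boundary. For $v\in Z$, let
\[
o(v)=e(v,V\setminus Z)\qquad\text{and}\qquad s(v)=x(v)+f(v)+\tfrac12o(v).
\]
By~\eqref{c1} and~\eqref{viol},
\begin{equation}\label{total}
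\sum_{v\in Z}(s(v)-1)<\theta-\frac{Cn}r.
\end{equation}

Let $P\subseteq Z$ be nonempty, and let $y$ be a vertex of least excess in $P$.
Lemma~\ref{local}(1) gives
\begin{equation}\label{weight}
e(y,P-y)\le\sum_{v\in P-y}(2s(v)+1).
\end{equation}
Also $e(y,Z-y)\ge r-2s(y)$ for every $y\in Z$. Taking $P=Z$, we get
$r\le\sum_Z(2s(v)+1)<3n+2\theta$. Hence
\begin{equation}\label{nlarge}
n\ge\frac r4\qquad\text{and}\qquad\sum_{v\in Z}(2s(v)+1)\le4n.
\end{equation}

Give each $v\in Z$ the initial charge $s(v)-1$. We apply the following rule in
two successive rounds.
\begin{quote}
Each vertex with positive charge divides it equally among its edges in $G[Z]$
(if it has any), and sends the shares to the other ends.
\end{quote}
A charge that is nonnegative stays nonnegative, and a negative charge never
decreases. In the first round, a vertex $y$ sends at least
$\frac{s(y)-1}{r+s(y)}\ge\frac{x(y)-1}{r+x(y)}$ along each of its edges in
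$G[Z]$.

Call a vertex \emph{poor} if its final charge is less than $-\theta/r$. A poor
vertex $v$ has $s(v)<1$, so it is low and $o(v)\le1$. Its final charge is at
least $-1$. By~\eqref{total} and~\eqref{nlarge},
\begin{equation}\label{many}
\text{there are more than }(C-5\theta)\,n/r\text{ poor vertices.}
\end{equation}
We will show that there are only $O(n/r)$ of them. All constants hidden in
$O(\cdot)$ and $\Omega(\cdot)$ are absolute; in particular, they do not depend on
$C$.

Call $y\in Z$ \emph{ordinary} if $s(y)\le M$. An ordinary vertex has degree at
most $2r$ and has $o(y)\le2M$. By Lemma~\ref{local}(1), it has at most $M+1$
edges to any one low vertex. The other vertices of $Z$ send at least
$\frac{M-1}{r+M}$ along each edge in the first round, while a poor vertex
receives less than $1$. Therefore
\begin{equation}\label{ord}
\text{all but at most }r/150\text{ edges at a poor vertex lead to ordinary
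vertices.}
\end{equation}

\subsection{Counting the Poor Vertices and the Main Result}
The plan is to split the poor vertices into $O(n/r)$ cliques, and to show that
most poor vertices lie in parts that extend to cliques of size nearly $r$. To
those we apply Lemma~\ref{witness}.

\begin{claim}\label{indep}
Every independent set $A$ of poor vertices has size $O(n/r)$.
\end{claim}
\begin{proof}
Count the triples $(a,y,y')$ such that $a\in A$ and $y,y'$ are distinct ordinary
neighbors of $a$. By~\eqref{ord}, each $a$ has $\Omega(r)$ ordinary neighbors, so
there are $\Omega(r^2|A|)$ triples. There are $O(rn)$ adjacent pairs of ordinary
vertices, and by Lemma~\ref{local}(2) each has at most $2M+1$ common neighbors in
$A$. So $O(rn)$ triples have $y$ adjacent to $y'$.

For the other triples, select each ordinary vertex outside $A$ independently with
probability $1/r$. Let $I$ be the set of selected vertices with no selected
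neighbor. For a triple with $y$ and $y'$ nonadjacent, consider the event that $y$
and $y'$ are the only selected vertices of $N(a)\cup N(y)\cup N(y')$. It has
probability at least $r^{-2}(1-1/r)^{5r}=\Omega(r^{-2})$, and it implies
$e(a,I)\ge2$. For fixed $a$, the events for different sets $\{y,y'\}$ are
disjoint. By Lemma~\ref{bip}, the number of $a\in A$ with $e(a,I)\ge2$ is at most
$(M+1)|I|$, whose expectation is $O(n/r)$. So there are $O(rn)$ triples of this
kind too. Thus $r^2|A|=O(rn)$.
\end{proof}

By Lemma~\ref{local}(5), the poor vertices induce a Gallai forest. Root it, and
divide it into \emph{parts} as follows. Each set $B^\circ$ with $B$ a clique is a
part, and every remaining vertex is a part on its own. List the parts moving away
from the roots, and in order around each cycle. Then each part is adjacent to at
most two earlier ones. So the parts split into three families, each consisting of
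pairwise nonadjacent low cliques. By Claim~\ref{indep}, there are $O(n/r)$ parts.

Fix a vertex $v_K$ in each part $K$. Let $e_K$ be the number of edges from $K$ to
ordinary vertices outside $N[v_K]$. Call $K$ \emph{tight} if $|K|\ge M^2$ and
$e_K<r|K|/150$.

\begin{claim}\label{loose}
The parts that are not tight contain $O(n/r)$ vertices in total.
\end{claim}
\begin{proof}
Let $\KK$ be one of the three families. Form $Y$ by selecting each ordinary
vertex outside $\bigcup\KK$ independently with probability $1/r$. We apply
Lemma~\ref{anchor}, with $v_K$ as the only anchor of $K$. Suppose that
$v\in K\in\KK$ has $j$ ordinary neighbors outside $N[v_K]$. None of them lies in
$\bigcup\KK$, and $j\le r$, so $v$ is exposed with probability at least $j/(2r)$.
Taking expectations gives
\[
\sum_{K\in\KK}\frac{e_K}{2(M+1)r}\le|\KK|+\frac{(M+1)n}r=O(n/r).
\]
Hence $\sum_Ke_K=O(n)$, and the parts with $e_K\ge r|K|/150$ have total size
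$O(n/r)$. So do the parts of size less than $M^2$, as there are only $O(n/r)$
parts.
\end{proof}

\begin{claim}\label{bigclique}
Each tight part $K$ lies in a clique $Q$ of ordinary vertices with
$|Q|\ge0.98r+1$.
\end{claim}
\begin{proof}
Let $Q$ consist of $K$ and all other ordinary vertices that have at least $M+2$
edges to $K$. By Lemma~\ref{local}(3), each of the latter is joined to every
vertex of $K$ by exactly one edge. By Lemma~\ref{local}(4), they are pairwise
adjacent. So $Q$ is a clique.

Consider the edges from $K$ to $V\setminus Q$. By~\eqref{ord}, at most $r|K|/150$
of them lead to vertices that are not ordinary. At most $r|K|/150$ lead to
ordinary vertices outside $N[v_K]$. At most $(M+1)r\le r|K|/150$ lead to ordinary
neighbors of $v_K$. Hence $(r+1-|Q|)|K|\le r|K|/50$.
\end{proof}

For the next two claims, fix a tight part $K$ and its clique $Q$. Among the low
vertices of $Q$, choose $u$ so that its twin class $T$ in $G$ is as large as
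possible.

\begin{claim}\label{twinclass}
$|T|<2r/3$.
\end{claim}
\begin{proof}
Suppose that $|T|\ge2r/3$. We first show that $u$ has at most $34$ edges to
vertices of $Z$ with excess at least $r/5$. Each such edge carries at least
$\frac17$ in the first round. If there were $35$ of them, every vertex of
$T\cap Z$ would have charge at least $4$ after that round, and would send at
least $4/r$ along each edge in the second round. Now $|T\cap Z|\ge|T|-2M\ge r/2$,
and each vertex of $K$ lies in $T$ or is adjacent to all of $T$. So no vertex of
$K$ would be poor, a contradiction.

By Lemma~\ref{local}(3), a neighbor $w\notin T$ of $u$ with $x(w)<|T|$ is joined
to each vertex of $T$ by exactly one edge. Its twin class lies in
$N(u)\setminus T$ if $w$ is low, and so is smaller than $T$. Thus $w$ is
replaceable for $(T,u)$, unless it is an end of a repeated edge of $u$.

Let $Q'$ consist of $u$ and its neighbors with excess less than $r/5$. By
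Lemma~\ref{local}(4), $Q'$ is a clique. Since $o(u)\le2M$, we have
$r+1-|Q'|\le2M+34<\theta/2$. So by Lemma~\ref{witness}(1,2), no vertex of $Q'$ is
replaceable for $(T,u)$. Hence $|T|\ge|Q'|-2\ge r-2M-35$. Now the same lemma,
with the clique $T+w$, shows that no vertex $w$ at all is replaceable for
$(T,u)$. So a neighbor of $u$ outside $T$ has excess at least $|T|$, unless it is
joined to $u$ by a single edge and that edge is repeated. In particular, at most
two low neighbors of $u$ lie outside $T$. Thus some poor vertex $v\in K$ lies in
$T$.

Define the \emph{worth} of an edge from $v$ to a vertex $y\notin T$ to be
$\frac12$ if $y\notin Z$. If $y\in Z$, it is the charge that $v$ receives along
this edge in the first round. Put $\beta=\frac{|T|-3}{2r}$. An edge to a vertex
of excess at least $|T|$ is worth at least $\beta$.

The repeated edges of $u$ end outside $T$, since a twin of $u$ is adjacent to all
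other neighbors of $u$. The two corresponding edges at $v$ are together worth at
least $\beta$. This is clear if one of their ends lies outside $Z$ or has excess
at least $|T|$. Otherwise their ends $y$ and $y'$ are distinct and nonadjacent,
so $x(y)+x(y')\ge|T|-1$ by Lemma~\ref{local}(4). Their total worth is then at
least $\frac{|T|-3}{r+|T|-1}\ge\beta$.

If $|T|\le r-2$, then $v$ has a third edge leaving $T$, and this edge is worth at
least $\beta$. Otherwise $|T|=r-1$. Then the two repeated edges have the same
end, by Lemma~\ref{ore}, so each is worth at least $\beta$. In both cases the
total worth is at least $2\beta\ge1-\theta/r$. So $v$ is not poor, a
contradiction.
\end{proof}

Call $w\in Z$ \emph{marked} if it is ordinary and there is a set
$Y\subseteq Z-w$ with
\begin{equation}\label{marked}
\partial Y\le r/10\qquad\text{and}\qquad\partial Y<4e(w,Y).
\end{equation}

\begin{claim}\label{manymarked}
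At least $r/6$ vertices of $Q$ are marked.
\end{claim}
\begin{proof}
Choose a set $K'$ of $M+2$ low vertices of $Q$ that contains $u$. By
Lemma~\ref{local}(1,3), $K'$ is a low clique, and every other vertex of $Q$ is
joined to each vertex of $K'$ by exactly one edge. By the choice of $u$, all but
at most two vertices of $Q\setminus(K'\cup T)$ are replaceable for $(K',u)$.
Claims~\ref{bigclique} and~\ref{twinclass} therefore give at least $r/4$
replaceable vertices $w\in Q$. By Lemma~\ref{witness}, their sets $Z_w$ are
pairwise disjoint and satisfy $c(Z_w)<r/25$. Put
\[
Y_w=Z_w\cap Z,\qquad O_w=Z_w\setminus Z,\qquad\Delta_w=2e(O_w,Z)-c(O_w).
\]

Let $S$ be the set of these vertices $w$ with $\Delta_w>1$. For $w\in S$ the sets
$O_w$ are nonempty and disjoint. If $S\ne\emptyset$, add to $Z$ all but one of
these sets. The result is a proper subset of $V$, and by~\eqref{c2} its cost is
at most $c(Z)-(|S|-1)$. This cost is positive by Lemma~\ref{gap}, so
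$|S|\le r/20+1$. Hence at least $r/6$ of the vertices $w$ have $\Delta_w\le1$. We
show that each of them is marked.

By~\eqref{c2}, and since $w\in Z\setminus Y_w$,
\[
c(Y_w)=c(Z_w)+\Delta_w-2e(O_w,Z\setminus Y_w)\le c(Z_w)+1-2e(w,O_w).
\]
So $c(Y_w)\le r/20$, and Lemma~\ref{witness}(1) gives $c(Y_w)<2e(w,Y_w)+1$. That
lemma also gives $e(w,Z_w)>\theta/2>o(w)$, so $Y_w\ne\emptyset$. By the
minimality of $Z$, the set $Y_w$ does not satisfy~\eqref{viol}. Hence
$\theta+\frac12\partial Y_w\le c(Y_w)$, and~\eqref{marked} holds with $Y=Y_w$.
\end{proof}

The next proof adapts the edge-weighting argument of Bencz\'ur and
Karger~\cite{BK}.

\begin{claim}\label{fewmarked}
There are $O(n/r)$ marked vertices.
\end{claim}
\begin{proof}
Start with $G[Z]$. As long as some component has an edge cut of size at most
$r/10$, delete a minimum edge cut of that component. If this cut has size
$\kappa$, give each of its edges weight $1/\kappa$. Say the process ends with $p$
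components. It takes fewer than $p$ steps, so the total weight is less than $p$,
and at most $pr/10$ edges are deleted.

Let $w$ be marked, with $Y$ as in~\eqref{marked}. The ends of an edge from $w$ to
$Y$ are separated in $G$ by a cut of size $\partial Y\le r/10$. So this edge is
eventually deleted, and its weight is at least $1/\partial Y$. Thus the edges at
$w$ have total weight more than $\frac14$, and at most $8p$ vertices are marked.

It remains to bound $p$. Call a final component $P$ \emph{heavy} if
$\sum_{v\in P}(2s(v)+1)\ge r/10$. By~\eqref{nlarge}, at most $40n/r$ components
are heavy. A component with two or more vertices has minimum degree more than
$r/10$, so it is heavy by~\eqref{weight}. A component that is not heavy is thus a
single vertex $y$, and it lost at least $r-2s(y)>r/2$ edges. So there are at most
$2p/5$ such components, and $\frac35p\le40n/r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech}]
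By Claim~\ref{manymarked}, each vertex of a tight part has at least $r/6-1$
marked neighbors. Marked vertices have degree at most $2r$. So by
Claim~\ref{fewmarked}, the tight parts contain $O(n/r)$ vertices in total. With
Claim~\ref{loose}, this shows that there are at most $C_0n/r$ poor vertices, for
an absolute constant $C_0$. Taking $C=C_0+5\theta$ contradicts~\eqref{many}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{exact}]
Let $G\in\CC_k$. If $G$ is not $(k-1)$-colorable, then both results follow from
Lemma~\ref{basic} and~\eqref{ky}. Otherwise, for $k>r_0$, Lemma~\ref{basic} and
Theorem~\ref{tech} with $h\equiv k-1$ give $d(G)>k-\frac C{k-1}$. For large $k$
this exceeds $k-\frac12$, which proves the corollary. Since always
$d(G)\ge k-1$, enlarging $C$ gives the theorem for all $k\ge4$.
\end{proof}

\section{Reducible Configurations}\label{reducible}
In this section $r\ge3$, and $G$ is any pair with no clique on $r+1$ vertices. We
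begin with an algebraic version of a familiar fact: a clique $K_m$ with lists of
size $m-1$ is uncolorable exactly when all the lists are equal. All rings are
commutative. For $F_1,\dots,F_m\in R[t]$, put
\[
\Phi=\prod_{i<j}(t_i-t_j)\prod_iF_i(t_i).
\]

\begin{lem}\label{ring}
Let $1\le m\le r$, and let $F_1,\dots,F_m\in R[t]$ be monic of degree $r+1-m$.
Then $\Phi\in(t_1^r,\dots,t_m^r)$ if and only if the $F_i$ are all equal and
divide $t^r$.
\end{lem}
\begin{proof}
Suppose that every $F_i$ equals $F$, where $F$ divides $t^r$. Then
$\Phi=\pm\det(t_i^{j-1}F(t_i))$. The quotient $t^r/F$ is monic of degree $m-1$,
so column operations turn the last column into $(t_i^r)_i$. Hence $\Phi$ lies in
the ideal.

For the converse we use induction on $m$. The case $m=1$ is trivial. For $m=2$,
let $a_i$ be the coefficient of $t^{r-2}$ in $F_i$. The coefficient of
$t_2^{r-1}$ in $\Phi$ is $(t_1-a_2)F_1(t_1)$. This is monic of degree $r$ and
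lies in $(t_1^r)$, so it equals $t_1^r$. In particular, $a_1=a_2$. By symmetry
$(t-a_1)F_2(t)=t^r$, and so $F_1=F_2$.

For $m\ge3$, let $R'=R[t_m]/\{g:gF_m(t_m)\in(t_m^r)\}$. Since $F_m$ is monic of
degree less than $r$, the map $R\to R'$ is injective. Over $R'$, the $m-1$
polynomials $(t-t_m)F_i(t)$ with $i<m$ satisfy the hypothesis. So they are equal
and divide $t^r$. Cancellation of a monic factor and division by a monic
polynomial work over any ring. Hence $F_1=\dots=F_{m-1}$, and $F_1$ divides $t^r$
in $R[t]$. By symmetry $F_m=F_1$ as well.
\end{proof}

For a pair $H$, let $R_H$ be the quotient of $\QQ[z_v:v\in V(H)]$ by the ideal of
all $g$ such that $gP_H$ has no admissible monomial. If $H$ is a subgraph of
$H'$, there is a natural homomorphism $R_H\to R_{H'}$. If $w\in V(H)$ and
$d_H(w)<h(w)$, then $R_{H-w}\to R_H$ is injective. Indeed, for $g$ not involving
$z_w$, the coefficient of $z_w^{d_H(w)}$ in $gP_H$ is $\pm gP_{H-w}$.

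\begin{lem}\label{clique}
Let $K$ be a nonempty set of at most $r$ vertices of a pair $H$, each of excess
$0$, and any two joined by exactly one edge. For $v\in K$, put
$F_v(t)=t^{f(v)}\prod(t-z_y)$, where the product is over the edges $vy$ with
$y\notin K$. Then $H$ is not AT if and only if, over $R_{H-K}$, the $F_v$ are all
equal and divide $t^r$.
\end{lem}
\begin{proof}
Each $F_v$ is monic of degree $r+1-|K|$. With $t_v=z_v$ for $v\in K$, we have
$P_H\prod_{v\in K}z_v^{f(v)}=\pm P_{H-K}\Phi$. So $H$ is not AT if and only if
$\Phi\in(t_v^r:v\in K)$ over $R_{H-K}$. Apply Lemma~\ref{ring}.
\end{proof}

The next two lemmas supply the operations used in Section~\ref{potential}.

\begin{lem}\label{twin}
Let $K$ be a low clique of $G$, and let $u\in K$. Let $w\notin K$ be joined to
each vertex of $K$ by exactly one edge. Form $G_w$ by deleting $w$ and adding a
twin of $u$, again called $w$.
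\begin{enumerate}
\item If $G$ is not AT and $x(w)<|K|$, then $G_w$ is not AT.
\item Let $w'\notin K$ be a neighbor of $w$ that is also joined to each vertex of
$K$ by exactly one edge, and let $W,W'\supseteq N[K]$. If neither $G_w[W]$ nor
$G_{w'}[W']$ is AT, then $G[W\cup W']$ is not AT.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $v\in K$, let $E_v=\prod(t-z_y)$ over the edges $vy$ with
$y\notin K+w$. By Lemma~\ref{clique}, the polynomials $(t-z_w)E_v$ are equal and
divide $t^r$ over $R_{G-K}$. Since $x(w)<|K|$, the degree of $w$ in $G-K$ is less
than $h(w)$, so $R_{G-K-w}$ embeds in $R_{G-K}$. Hence the $E_v$ are equal and
divide $t^r$ over $R_{G-K-w}$. Now apply Lemma~\ref{clique} to the low clique
$K+w$ of $G_w$.

(2) For $v\in K$, let $S_v=\prod(t-z_y)$ over the edges $vy$ with
$y\notin K\cup\{w,w'\}$. Let $H=G[W\cup W']-K$, and form $H_0$ from $H$ by
deleting one edge $ww'$. Both $G[W]-K-w$ and $G[W']-K-w'$ are subgraphs of $H_0$.
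Apply Lemma~\ref{clique} to $K+w$ in $G_w[W]$, and to $K+w'$ in $G_{w'}[W']$. We
find that over $R_{H_0}$ all the $S_v$ equal one polynomial $S$, and that both
$(t-z_w)S$ and $(t-z_{w'})S$ divide $t^r$.

Write $t^r=(t-z_w)SU$. Then $t-z_{w'}$ divides $(t-z_w)U$, so
$(z_{w'}-z_w)U(z_{w'})=0$ in $R_{H_0}$. Since $P_H=\pm(z_{w'}-z_w)P_{H_0}$, this
says that $U(z_{w'})=0$ in $R_H$. So $(t-z_w)(t-z_{w'})S$ divides $t^r$ over
$R_H$, and Lemma~\ref{clique} shows that $G[W\cup W']$ is not AT.
\end{proof}

For vertices $y$ and $y'$, put $\sigma_m=\sum_{i=0}^mz_y^iz_{y'}^{m-i}$. This is
the coefficient of $t$ in the remainder of $t^{m+1}$ modulo $(t-z_y)(t-z_{y'})$.

\begin{lem}\label{contract}
Let $T$ be a low clique of size $r-1$ whose vertices are all adjacent to two
distinct nonadjacent vertices $y,y'\notin T$. Form $G^*$ from $G-T$ by
identifying $y$ and $y'$ to a vertex $y^*$ with $h(y^*)=h(y)+h(y')-r$. If $G$ is
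not AT, then $G^*$ is not AT.
\end{lem}
\begin{proof}
By Lemma~\ref{clique}, $\sigma_{r-1}P_{G-T}$ has no admissible monomial. Consider
an admissible monomial $z_{y^*}^j\mu$ of $G^*$, where $\mu$ does not involve
$z_{y^*}$. Since $j<h(y^*)\le h(y)$, its coefficient in $P_{G^*}$ equals, up to
sign, the coefficient of $z_y^{h(y)-1}z_{y'}^{j+r-h(y)}\mu$ in
$\sigma_{r-1}P_{G-T}$. The latter monomial is admissible, so this coefficient is
$0$.
\end{proof}

The remaining lemmas describe the structure of irreducible pairs. We use
repeatedly that $h_Z(v)=d_{G[Z]}(v)-x(v)$.

\begin{lem}\label{local}
Let $G$ be irreducible, let $y$ and $y'$ be distinct vertices, and let $K$ be a
low clique.
\begin{enumerate}
\item At most $x(y)+x(y')+1$ edges join $y$ and $y'$.
\item If $y$ and $y'$ are adjacent, then they have at most $x(y)+x(y')+1$
pairwise nonadjacent low common neighbors.
\item If $y\notin K$ and $e(y,K)\ge x(y)+2$, then $y$ has the same number $q$ of
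edges to each vertex of $K$, and $x(y)\ge(q-1)|K|$.
\item If $y,y'\notin K$ are nonadjacent, and each is joined to every vertex of
$K$ by exactly one edge, then $x(y)+x(y')\ge|K|-1$.
\item Every set of low vertices induces a Gallai forest.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Say $q\ge x(y)+x(y')+2$ edges join them. Then
$z_y^{q-x(y)-1}z_{y'}^{x(y)+1}$ appears in $(z_y-z_{y'})^q$, and it is admissible
for the residual pair on $\{y,y'\}$. This is a contradiction.

(2) Say $q\ge1$ edges join $y$ and $y'$, and $A$ is a set of
$m\ge x(y)+x(y')+2$ such common neighbors. Let $Z=A\cup\{y,y'\}$. Suppose that
$a\in A$ has $\alpha_a$ edges to $y$ and $\beta_a$ edges to $y'$. The coefficient
of $\prod_az_a^{h_Z(a)-1}$ in $P_{G[Z]}$ is
\[
\pm(z_y-z_{y'})^q\prod_{a\in A}(\alpha_az_y+\beta_az_{y'}).
\]
The monomial $z_y^iz_{y'}^{q+m-i}$ is admissible whenever
$x(y')+1\le i\le q+m-1-x(y)$, and this range contains two consecutive integers.
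By Rolle's theorem, a polynomial whose roots are all real and nonzero has no two
consecutive zero coefficients. So the residual pair on $Z$ is AT, a
contradiction.

(3) Put $m=|K|$, and let $y$ have $q_v$ edges to $v\in K$. Apply
Lemma~\ref{clique} to the residual pair on $K+y$. The ring is
$\QQ[z_y]/(z_y^j)$, where $j=e(y,K)-x(y)\ge2$, and
$F_v=t^{r+1-m-q_v}(t-z_y)^{q_v}$. Comparing second coefficients shows that all
the $q_v$ equal some $q\ge1$. So $(t-z_y)^q$ divides $t^{m+q-1}$. Differentiating
$q-1$ times and setting $t=z_y$ gives $z_y^m=0$. Hence $qm-x(y)=j\le m$.

(4) Put $m=|K|$, and apply Lemma~\ref{clique} to the residual pair on
$K\cup\{y,y'\}$. It shows that $(t-z_y)(t-z_{y'})$ divides $t^{m+1}$, so
$\sigma_m$ has no admissible monomial. But if $x(y)+x(y')\le m-2$, then
$z_y^{m-x(y)-1}z_{y'}^{x(y)+1}$ is admissible.

(5) By (1), the low vertices induce a simple graph. Hladk\'y, Kr\'al', and
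Schauz~\cite{HKS} proved that a connected simple graph with a block that is
neither a clique nor an odd cycle is $h$-AT for $h(v)=d(v)$. Apply this to the
residual pair on each component.
\end{proof}

Both of our last two lemmas rest on a standard consequence of Hall's theorem
(compare~\cite{Hakimi}).

\begin{lem}\label{hall}
Let $D$ be a multigraph in which each vertex $v$ has a nonnegative integer demand
$g(v)$, and suppose that $\size{D}>\sum_vg(v)$. Then $D$ has a nonempty induced
subgraph whose edges can be assigned to their ends so that each of its vertices
$v$ gets at least $g(v)$ edges.
\end{lem}
\begin{proof}
Take a minimal induced subgraph $D'$ that satisfies the same inequality. For each
nonempty $S\subseteq V(D')$, the graph $D'-S$ does not satisfy it. So at least
$\sum_{v\in S}g(v)$ edges of $D'$ meet $S$, and Hall's theorem applies.
\end{proof}

In Claim~\ref{indep}, the next lemma and Lemma~\ref{local}(2) together replace
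the kernel argument of~\cite{KRkernel,Rab16}, which is not known to work for the
Alon--Tarsi number.

\begin{lem}\label{bip}
Let $G$ be irreducible, and let $A$ and $I$ be disjoint independent sets, where
every vertex of $A$ is low. Then $e(A,I)\le|A|+\sum_{y\in I}(x(y)+1)$.
Consequently, at most $\sum_{y\in I}(x(y)+1)$ vertices $a\in A$ have
$e(a,I)\ge2$.
\end{lem}
\begin{proof}
Otherwise, apply Lemma~\ref{hall} to $G[A\cup I]$ with demands $x(v)+1$, and let
$Z$ be the vertex set obtained. From the factor of $P_{G[Z]}$ belonging to each
edge, take the variable of the end to which that edge is \emph{not} assigned. The
resulting monomial is admissible for $h_Z$. As $G[Z]$ is bipartite, no terms of
$P_{G[Z]}$ cancel. So the residual pair on $Z$ is AT, a contradiction. For the
second statement, discard the vertices of $A$ with no neighbor in $I$.
\end{proof}

The final lemma extends an idea of Kostochka and Stiebitz~\cite{KS} and of
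Kierstead and Rabern~\cite{KR}: to color a low clique, it suffices to give two of
its vertices different lists.

\begin{lem}\label{anchor}
Let $G$ be irreducible, let $\KK$ be a family of pairwise nonadjacent low
cliques, and let $Y$ be a set of vertices disjoint from $\bigcup\KK$. In each
$K\in\KK$, declare some vertices to be \emph{anchors}. Call any other vertex of
$K$ \emph{exposed} if it has a neighbor in $Y$ that is nonadjacent to some anchor
of $K$. Then the number of exposed vertices is at most
$|\KK|+\sum_{y\in Y}(x(y)+1)$.
\end{lem}
\begin{proof}
Suppose not. Form a bipartite multigraph on $\KK\cup Y$ with one edge for each
exposed vertex $v$; it joins the clique containing $v$ to one neighbor $y_v$ as
in the definition. Apply Lemma~\ref{hall}, with demand $1$ at each clique and
$x(y)+1$ at each $y\in Y$. We obtain $\KK'\subseteq\KK$ and $Y'\subseteq Y$, and
we put $Z=Y'\cup\bigcup\KK'$. For each $K\in\KK'$, choose an exposed vertex
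$v(K)$ whose edge is assigned to $K$. Choose also an anchor $a(K)$ of $K$ that is
not adjacent to $y_{v(K)}$.

We work in the residual pair on $Z$, which is not AT. For $K\in\KK'$, form $F_v$
and $\Phi$ as in Lemma~\ref{clique}. Let $J_K$ be the ideal of
$\QQ[z_y:y\in Y']$ generated by the coefficients in $\Phi$ of the monomials
$\prod_{v\in K}t_v^{i_v}$ with all $i_v<r$. The cliques are nonadjacent and the
pair is not AT. Hence $P_{G[Y']}\prod_Kg_K$ has no admissible monomial whenever
$g_K\in J_K$ for all $K$.

By Lemma~\ref{ring}, the polynomials $F_v$ with $v\in K$ agree modulo $J_K$.
Comparing second coefficients shows that $J_K$ contains the linear form
\[
g_K=\sum_{y\in Y'}\big(e(v(K),y)-e(a(K),y)\big)z_y.
\]
This form is nonzero, because $y_{v(K)}\in Y'$. So $P_{G[Y']}\prod_Kg_K\ne0$. The
degree of this product in $z_y$ is at most the number of edges from $y$ to the
rest of $Y'$ and to the vertices $v(K)$ and $a(K)$. This count omits the
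$x(y)+1$ or more edges assigned to $y$, since they lead to other exposed
vertices. So the degree is less than $d_{G[Z]}(y)-x(y)=h_Z(y)$. Thus every
monomial of the product is admissible, a contradiction.
\end{proof}

\end{document}
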